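\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\Y}{\Sigma\times\mathbb S^1}
\newcommand{\N}{\mathcal N}
\newcommand{\F}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\ev}{\mathrm{even}}
\newcommand{\ox}{\otimes}
\newcommand{\x}{\times}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Fukaya category of the moduli space of stable bundles]
{Fukaya category of the moduli space of stable bundles at the second
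eigenvalue and Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{Key words: Fukaya category, Floer homology, stable bundles,
Hochschild cohomology.\\
Mathematics Subject Classification. Primary: 53D37. Secondary: 57R58, 16E40.}

\begin{document}

\begin{abstract}
Let $\N_g$ be the moduli space of stable bundles of rank two and fixed odd
determinant over a Riemann surface $\Sigma$ of genus $g\ge2$. We compute the
summand of the derived Fukaya category of $\N_g$ which belongs to an eigenvalue
of $c_1$ of second largest modulus. It is the derived Fukaya category of $\Sigma$
tensored with a Clifford algebra on $g$ generators. This settles a conjecture of
Smith: it is true for even $g$, and for odd $g$ it is false as stated and true
once the Clifford factor is inserted.

\noindent Three applications follow:\\
$\bullet$ This summand is a category of matrix factorisations in $3g-3$ variables.\\
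$\bullet$ Floer cohomology in $\N_g$ computes intersection numbers of hyperelliptically
symmetric curves on $\Sigma$.\\
$\bullet$ The second eigenspace of the instanton homology of a hyperelliptic mapping
torus is computed on its fibre.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:1}

Let $\Sigma$ be a closed Riemann surface of genus $g\ge2$, and let $\N_g$ be the moduli
space of stable bundles over $\Sigma$ of rank two and fixed odd determinant. It is a Fano
manifold of complex dimension $3g-3$. Its Fukaya category consists of orthogonal summands
$\F(\N_g;\lambda)$, one for each eigenvalue $\lambda$ of quantum multiplication by $c_1$.
By the work of Mu\~noz~\cite{Mu2,Mu3} these eigenvalues are
$$
 \pm8(g-1),\quad \pm8(g-2)\sqrt{-1},\quad \pm8(g-3),\quad\ldots,\quad0 .
$$
The relation between Donaldson and Seiberg-Witten invariants suggests that the summands
with $|\lambda|=8(g-1-k)$ are governed by the $k$-th symmetric product of $\Sigma$. For
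$k=1$, Smith~\cite[conjecture 1.9]{Sm} predicted an equivalence of split-closed
triangulated categories
\begin{equation}
 D^\pi\F(\N_g;\lambda)\simeq D^\pi\F(\Sigma),\qquad \lambda=\pm8(g-2)\sqrt{-1}.
\label{eqn:conj}
\end{equation}
(His label for this summand is $4(g-2)$, the modulus of the eigenvalue of $c_1/2$.)
He proved it for $g=2$, where $\N_2$ is an intersection of two quadrics.

For $g\ge3$ the closest results known to us are the following. Daemi and
Scaduto~\cite{DS1,DS2} show that the mapping class group acts faithfully on $\N_g$ up to
symplectic isotopy, and on its Fukaya category. Belmans, Galkin and
Mukhopadhyay~\cite{BGM} construct Lagrangian tori in $\N_g$ and compute their potentials.
Neither work identifies the category in~\eqref{eqn:conj}.

We shall prove (theorem~\ref{thm:main}) that for every $g\ge2$
\begin{equation}
 D^\pi\F(\N_g;\lambda)\simeq D^\pi\big(\F(\Sigma)\ox\Cl_g\big),
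 \qquad \lambda=\pm8(g-2)\sqrt{-1},
\label{eqn:main}
\end{equation}
where $\Cl_g$ is the Clifford algebra on $g$ odd generators. For even $g$ this factor has
no effect and~\eqref{eqn:conj} follows. For odd $g$ it cannot be removed, since the two
sides of~\eqref{eqn:conj} satisfy Poincar\'e dualities of opposite parities. The
equivalence is induced by an $A_\infty$-equivalence, after the higher products on one side
are rescaled by a constant which we do not determine.

One ingredient comes from Mu\~noz's paper~\cite{Mu1} on Donaldson invariants. There the Floer
ring of $\Y$, or its Fukaya-Floer deformation, acts on the relative invariants of all
$4$-manifolds bounded by $\Y$. Filtering the ring by the genus gives its eigenvalues. The
nilpotence of one element then yields a finiteness theorem for all $4$-manifolds with
$b^+>1$, and a bound on a rank, attained by examples, determines the reduced theory. We use
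the Floer ring and the same filtration, viewing the ring as the endomorphisms of the
diagonal of $\N_g$. Its factor at $\lambda$ is zero in genus $g-2$, is $\CC$ in genus
$g-1$, and is a local ring with two-dimensional even part in genus $g$. The first two
facts produce a chain of $2g$ spherical objects. Locality makes one element nilpotent, and
this shows that the chain generates. The dimension of the even part then determines all the
higher products, with no count of holomorphic polygons.

This last step is a rigidity theorem (theorem~\ref{thm:rigid}), which characterises
$\F(\Sigma)$ by the size of its Hochschild cohomology. Identifying a Fukaya category by
classifying $A_\infty$-structures is an idea of Seidel~\cite{Se2}, used also
in~\cite{Ef,Sm}, where the leading coefficients are found geometrically. The $\ZZ$-graded
structures on algebras like ours were studied by Lekili and Perutz~\cite{LP} and by Lekili
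and Ueda~\cite{LU}. Our generation argument adapts those of Seidel~\cite{Se1}, Abouzaid and
Smith~\cite{AS} and Smith~\cite{Sm} to the fibred Dehn twists of Wehrheim and
Woodward~\cite{WW3}.

Sections~\ref{sec:2} and~\ref{sec:3} state the facts that we quote about Fukaya categories
and Lagrangian correspondences. In section~\ref{sec:4} we extract the outer local factors
of the Floer ring of $\Y$. Section~\ref{sec:5} is purely algebraic and contains the rigidity
theorem. We prove~\eqref{eqn:main} in section~\ref{sec:6}, and the applications occupy
section~\ref{sec:7}.

\section{Review of Fukaya categories}
\label{sec:2}

General references for this section are~\cite{Se1} and~\cite[section 2]{Sh}.

\subsection{$A_\infty$-categories}
\label{subsec:alg}
Our $A_\infty$-categories are $\CC$-linear, $\ZZ/2$-graded and cohomologically unital, with
finite dimensional cohomology between any two objects. The split-closed triangulated
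envelope of $\cC$ will be called its {\bf envelope}, and $D^\pi\cC$ is the associated
triangulated category. The symbols $\Hom$ and $\End$ denote morphisms of both parities in
cohomology. Hochschild cohomology $HH^*(\cC)$ depends only on the envelope.

We say that $\cC$ is {\bf Calabi-Yau of parity $d$} if its diagonal bimodule is
quasi-isomorphic to its dual shifted by $d$. Then there are traces $\End(X)\to\CC$ of parity
$d$ on $D^\pi\cC$, cyclically invariant up to sign, such that
\begin{equation}
 \Hom(Y,X)\ox\Hom(X,Y)\to\End(X)\to\CC
\label{eqn:dual}
\end{equation}
is a perfect pairing.

For $\kappa\in\CC^*$, the {\bf rescaling} $\cC^\kappa$ is obtained by replacing each product
$\mu^r$ with $\kappa^{r-2}\mu^r$. This operation commutes with taking envelopes and preserves
Hochschild cohomology. If we regard $\cC$ and $\cC^\kappa$ as $2$-periodic $\ZZ$-graded
categories, multiplication by $\kappa^{-k}$ in degree $k$ is an isomorphism between them. So
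$D^\pi\cC\simeq D^\pi\cC^\kappa$ as $\CC$-linear triangulated categories.

The category $\cC\ox\Cl_k$ has the objects of $\cC$, and its morphism spaces are tensored
with $\Cl_k$. The algebra $\Cl_k$ is separable, has graded centre $\CC$, and has a
non-degenerate trace of parity $k$. So tensoring with it preserves Hochschild cohomology and
adds $k$ to the Calabi-Yau parity. For even $k$ it is a graded matrix algebra, and the
envelope does not change.

\subsection{Monotone manifolds}
Let $X$ be a closed simply connected monotone symplectic manifold with a background class
$\fb\in H^2(X;\ZZ/2)$. A {\bf brane} is a closed oriented monotone Lagrangian $L$, with a
spin structure relative to $\fb$ and a unitary local system of rank one. Let $m_0(L)$ be its
weighted count of discs of Maslov index two. The branes with $m_0=\lambda$ form a category
$\F(X;\lambda)$, which is Calabi-Yau of parity $\dim_\CC X$.

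The quantum cohomology $QH^*(X)$, in which a sphere $u$ carries the sign $(-1)^{\fb(u)}$,
acts centrally on Floer cohomology, and $c_1$ acts on $HF(L,L)$ as $m_0(L)$. We write
$QH^*(X)_\lambda$ for the generalised $\lambda$-eigenspace of $c_1$. Oh's spectral sequence
gives
\begin{equation}
 \dim HF(L,L)\le\dim H^*(L;\CC).
\label{eqn:oh}
\end{equation}
For a torus $L$ of dimension $k$, the number $m_0$ is a Laurent polynomial in the holonomy,
called the potential. At a non-degenerate critical point of the potential,
$HF(L,L)\cong\Cl_k$ (see~\cite[section 4]{Sh}).

\subsection{The surface}
Let $\F(\Sigma)$ be the balanced Fukaya category over $\CC$, as in~\cite{Se2,Sm}. Fix a point
$p\in\Sigma$ and simple closed curves $\delta_1,\ldots,\delta_{2g}$ in $\Sigma-\{p\}$ such
that consecutive ones meet transversely once and the others are disjoint. Their Dehn twists
satisfy
\begin{equation}
 (\tau_1\cdots\tau_{2g})^{4g+2}=1
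\label{eqn:chain}
\end{equation}
in the mapping class group of $(\Sigma,p)$.

\begin{prop}[\cite{Se2,Ef}]
\label{prop:surface}
The category $\F(\Sigma)$ is Calabi-Yau of odd parity and is split-generated by
$\delta_1,\ldots,\delta_{2g}$. Its envelope is that of the category of matrix factorisations
of
$$
 W=-xyz+x^{2g+1}+y^{2g+1}+z^{2g+1}\in\CC[[x,y,z]],
$$
equivariant under $\ZZ/(2g+1)$ acting with weights $(1,1,-2)$. Moreover
$\dim HH^{\ev}(\F(\Sigma))=2$.
\end{prop}

Generation follows from~\eqref{eqn:chain} by the criterion of~\cite[section 6]{Se2}. The
last assertion follows from the mirror description by~\cite{Dy,PV}: the invariant part of the
Jacobian ring of $W$ has basis $1,xyz$, and each non-trivial group element contributes one
odd class.

\section{Review of Lagrangian correspondences}
\label{sec:3}

\subsection{Quilted Floer cohomology}
A correspondence from $X$ to $X'$ is a brane $K\subset X^-\x X'$, and $K^t$ is its transpose.
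Signs are arranged so that $m_0(L\x L')=m_0(L')-m_0(L)$. Our correspondences will have
$m_0=0$, and our ambient manifolds will be spin. A geometric composition is {\bf embedded} if
the fibre product which defines it is transverse and embeds in the product of the two outer
manifolds. We use quilts in the monotone setting, as in~\cite[section 3]{Sm}. For part (iii)
below see also~\cite{AS}.

\begin{thm}[\cite{WW1,WW2,WW4,MWW}]
\label{thm:quilts}
\
\begin{itemize}
\item[(i)] $\F(X;\lambda)$ is a full subcategory of a category $\F^\#(X;\lambda)$ whose objects
are sequences $(L,K_1,\ldots,K_r)$ ending in $X$, with $m_0(L)=\lambda$. Appending a
correspondence $K$ is an $A_\infty$-functor, adjoint in cohomology (up to shift) to appending
$K^t$. Replacing two consecutive terms by their composition, if it is embedded, gives an
isomorphic object.
\item[(ii)] The quantum cohomology of every manifold in a sequence acts on the endomorphisms
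of that sequence. Two manifolds joined by a correspondence give the same action of $c_1$. For
a product of correspondences this holds in each factor.
\item[(iii)] There is an $A_\infty$-functor $\Psi$ from $\F(X^-\x X;0)$ to bimodules over
$\F(X;\lambda)$, such that $\Psi(K)(L,L')$ has cohomology $\Hom((L,K),L')$. It takes the
diagonal $\Delta$ to the diagonal bimodule, the graph $\Gamma(\phi)$ of a symplectomorphism to
its graph bimodule, and products of objects of $\F(X;\lambda)$ to tensor products of Yoneda
modules. It is cohomologically fully faithful on these products.
\end{itemize}
\end{thm}

Part (ii) is the identity $c_1(X^-\x X')=m_0(K)=0$ in $HF(K,K)$. It implies that
$\F^\#(X;\lambda)$ is cohomologically zero when $QH^*(X)_\lambda=0$.

For $K\in\F(X^-\x X;0)$, the action of $c_1(X)$ splits $K$ naturally into summands
$K_\lambda$ in the derived category. We have $\End(\Delta_\lambda)=QH^*(X)_\lambda$ and
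$\Psi(K)\cong\Psi(K_\lambda)$.

\subsection{Dehn twists and $\N_g$}
As a symplectic manifold,
$$
 \N_g=\Big\{(A_1,B_1,\ldots,A_g,B_g)\in SU(2)^{2g}\ :\ \prod[A_i,B_i]=-1\Big\}\Big/SO(3),
$$
a space of representations of $\pi_1(\Sigma-\{p\})$. Thus $\N_1$ is a point and $\N_0$ is
empty. For $g\ge2$ it is simply connected, $H^2(\N_g;\ZZ)=\ZZ\alpha$ and $c_1=2\alpha$. The
rank three real bundle $V$ associated to this quotient has $w_2(V)=\alpha\bmod2$.

For a non-separating curve $\delta\subset\Sigma-\{p\}$, let $C_\delta\subset\N_g$ be the set
where the holonomy along $\delta$ is $-1$. Choose generators so that this holonomy is $A_g$.
Forgetting $B_g$ presents $C_\delta$ as the unit sphere bundle of $\RR\oplus V$ over
$\N_{g-1}$. In this way $C_\delta$ is a simply connected Lagrangian correspondence from
$\N_{g-1}$ to $\N_g$, of minimal Maslov number four. We give $\N_g$ the background class zero
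and $\N_{g-1}$ the class $\fb=w_2(V)$, so that $C_\delta$ is relatively spin. Put
$$
 \widetilde C_\delta=C_\delta\x_{\N_{g-1}}C_\delta\subset\N_g^-\x\N_g .
$$

\begin{thm}[{\cite[sections 3 and 7]{WW3}}]
\label{thm:triangle}
The symplectomorphism $\hat\tau_\delta$ of $\N_g$ induced by the Dehn twist along $\delta$ is
Hamiltonian isotopic to the fibred Dehn twist along $C_\delta$. Up to shifts, there is an
exact triangle
$$
 \widetilde C_\delta\to\Delta\to\Gamma(\hat\tau_\delta)\to\widetilde C_\delta[1]
$$
in $D^\pi\F(\N_g^-\x\N_g;0)$.
\end{thm}

\subsection{Tori}
We need one Lagrangian in the moduli space of genus $g-1$.

\begin{thm}[\cite{BGM}]
\label{thm:BGM}
For $h\ge2$ there is a monotone Lagrangian torus in $\N_h$ whose potential has a
non-degenerate critical point at the trivial local system, with value $8(h-1)$.
\end{thm}

Indeed, the potential found in~\cite{BGM} is that of a trivalent graph of genus $h$. Each of
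the $2h-2$ vertices contributes four monomials with coefficient one, whose exponents add up
to zero. So the trivial local system is critical, and the logarithmic Hessian there is
positive definite.

\begin{lem}
\label{lem:torus}
Let $g\ge2$ and $\lambda=\pm8(g-2)\sqrt{-1}$. With background class $\fb$, there is a torus
brane $T\subset\N_{g-1}$ with $m_0(T)=\lambda$ and $HF(T,T)\cong\Cl_{3g-6}$.
\end{lem}

\begin{proof}
For $g=2$ take the point. Otherwise take the torus of theorem~\ref{thm:BGM}. The class
$\alpha|_T$ is torsion, hence zero. So $\fb$ lifts to
$\tilde\fb\in H^2(\N_{g-1},T;\ZZ/2)$, and this gives a relative spin structure in which a
disc $u$ acquires the sign $(-1)^{\tilde\fb(u)}$. Let $\mu(u)$ be the Maslov index. The
character
$$
 u\mapsto(-1)^{\tilde\fb(u)}(\pm\sqrt{-1})^{\mu(u)/2}
$$
of $H_2(\N_{g-1},T)$ is trivial on $H_2(\N_{g-1})$, where $\mu/2=2\alpha$. It is therefore the
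holonomy of a local system on $T$. After twisting by this local system, the new potential is
$\pm\sqrt{-1}$ times the old one.
\end{proof}

\section{Floer homology of $\Y$}
\label{sec:4}

Let $HF^*_g$ be the instanton Floer ring of $\Y$, for the $SO(3)$-bundle with $w_2$ dual to
the circle. It is generated by even classes $\alpha,\beta$ and a $2g$-dimensional space $H^3$
of odd classes. Let $\gamma$ be the invariant quadratic expression in the latter, and let
$\Lambda^k_0H^3$ be the primitive part of $\Lambda^kH^3$. For $i\in\ZZ$, let $R_i$ be the
one-dimensional module on which $\gamma=0$ and
$$
 (\alpha,\beta)=(4i,-8)\quad\text{for $i$ odd},\qquad
 (\alpha,\beta)=(4i\sqrt{-1},8)\quad\text{for $i$ even}.
$$

\begin{prop}[{\cite[section 4]{Mu1}, \cite{Mu2,Mu3}}]
\label{prop:munoz}
There are quotients $F_r$ of $\CC[\alpha,\beta,\gamma]$, independent of $g$, with $F_0=0$ and
$$
 HF^*_g=\bigoplus_{k=0}^{g-1}\Lambda_0^kH^3\ox F_{g-k}.
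$$
With $\overline F_r=F_r/\gamma F_r$, there are exact sequences of
$\CC[\alpha,\beta,\gamma]$-modules
$$
 0\to F_{r-1}\stackrel{\gamma}{\to}F_r\to\overline F_r\to0,\qquad
 0\to\bigoplus_{|i|\le r,\ i\equiv r\,(2)}R_i\to\overline F_{r+1}\to\overline F_r\to0 .
$$
There is a ring isomorphism $QH^*(\N_g)\cong HF^*_g$ which takes $\alpha$ to
$\pm(\sqrt{-1})^g\alpha$.
\end{prop}

\begin{prop}
\label{prop:local}
Let $g\ge1$, and give $\N_g$ any background class. The eigenvalues $\lambda$ of $c_1$ have
modulus at most $8(g-1)$, and for each of them $QH^*(\N_g)_\lambda$ is a local ring. If
$|\lambda|=8(g-1)$ this ring is $\CC$. If $|\lambda|=8(g-2)$ its even part has dimension $2$
and its odd part has dimension $2g$.
\end{prop}

\begin{proof}
Changing the background class changes the sign of the quantum parameter, which has degree
four. This gives an isomorphic ring in which $c_1$ is multiplied by $\sqrt{-1}$. So we may
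work with $2\alpha$ acting on $HF^*_g$.

By proposition~\ref{prop:munoz}, the composition factors of $F_r$ are the $R_i$ with $|i|<r$.
The eigenvalue of $\alpha$ determines $i$, hence the eigenvalue of $\beta$. The odd generators
are nilpotent, so each generalised eigenspace is local.

If $|i|=r-1$, then $R_i$ occurs once in $\overline F_r$ and does not occur in $F_{r-1}$. So it
occurs once in $F_r$. If $|i|=r-2$, it occurs once in $\overline F_r$ and once in $F_{r-1}$,
so twice in $F_r$. Thus for $|i|=g-1$ only the term $k=0$ contributes, with dimension $1$. For
$|i|=g-2$ the terms $k=0$ and $k=1$ contribute, with dimensions $2$ and $2g$.
\end{proof}

\section{$A_\infty$-structures on a chain}
\label{sec:5}

Throughout this section $n\ge4$ is even, and $\cC$ is Calabi-Yau of odd parity.

\begin{defn}
\label{def:chain}
A {\bf chain} of length $n$ is a sequence of objects $S_1,\ldots,S_n$ of $D^\pi\cC$ such that
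$\dim\Hom(S_i,S_j)$ is $2$ for $i=j$, is $1$ for $|i-j|=1$, and is $0$ otherwise.
\end{defn}

By~\eqref{eqn:dual}, $\End(S_i)$ is spanned by the identity and an odd element
$\epsilon_i=f'f$, where $f$ maps $S_i$ to a neighbour. We have $f\epsilon_i=0$ by parity, so
$\epsilon_i^2=0$.

\subsection{The cohomology algebra}
Let $B=\CC[x]/(x^{n+1})$ with $x$ even, and let $\sigma$ be the odd generator of $\Cl_1$.
Give $x$ weight $1$ and $\sigma$ weight $n$, with weights taken in $\ZZ/2n$. Let $A$ be the
graded linear category with objects $P_i$, $i\in\ZZ/2n$, in which $\Hom(P_i,P_j)$ is the part
of weight $j-i$ of $B\ox\Cl_1$. Thus $\sigma$ is an odd isomorphism from $P_i$ to $P_{i+n}$.
The objects $P_1,\ldots,P_n$ span the path category of an oriented $n$-cycle, with one odd
arrow $x\sigma:P_n\to P_1$, modulo the paths of length $n+1$.

\begin{lem}
\label{lem:algebra}
Given a chain, there is a full subcategory of the cohomology category of the envelope of
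$\cC$ which is isomorphic to $A$. Up to shifts, $S_1=P_1$ and $S_{k+1}$ is the cone of
$x:P_k\to P_{k+1}$.
\end{lem}

\begin{proof}
Put $P_1=S_1$. Suppose that $P_k$ is an iterated extension of $S_1,\ldots,S_k$, each used
once, with $\dim\End(P_k)=2$. Then $\Hom(S_{k+1},P_k)$ is spanned by one morphism $f$, which
we make even by shifting $S_{k+1}$. Let $P_{k+1}$ be its cone and let $x_k:P_k\to P_{k+1}$ be
the canonical map.

By duality, composition with $f$ maps $\Hom(P_k,S_{k+1})$ isomorphically onto the odd part of
$\End(P_k)$. So $x_k$ is a basis of $\Hom(P_k,P_{k+1})$. Composition with $f$ also maps
$\End(S_{k+1})$ onto $\Hom(S_{k+1},P_k)$, so $\Hom(S_{k+1},P_{k+1})$ has dimension one. Hence
$\dim\End(P_{k+1})\le2$, and duality gives equality.

For $i<j$ we have $\Hom(P_i,S_{j+1})=0$. By induction on $j$, the product $x_{j-1}\cdots x_i$
is then a basis of $\Hom(P_i,P_j)$. Dually, $\Hom(P_j,P_i)$ is odd and one-dimensional. Let
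$x_n$ span $\Hom(P_n,P_1)$. The cycle $x_n\cdots x_1$ has non-zero trace, and so do its cyclic
permutations. Therefore all paths of length at most $n$ are non-zero, and they form a basis
of the morphisms. Paths of length $n+1$ vanish by parity. Finally put $P_{i+n}=P_i[1]$.
\end{proof}

\subsection{Hochschild cohomology of $A$}
The {\bf length} of a Hochschild cochain is its number of inputs. Its parity is its length
plus its parity as a linear map, so that $A_\infty$-structures are even. Let $\fg$ be the
product, over all lengths, of the spaces of cochains of $B$ of weight zero. The parity of a
cochain in $\fg$ is that of its length. Tensoring with the multiplication of $\Cl_1$ gives a
map $\iota$ from $\fg$ to the cochains of $A$, which preserves lengths and Gerstenhaber
brackets.

Let $E=x\,\partial/\partial x$, and let $\theta$ be the $2$-cocycle of $B$ with
$\theta(x^a,x^b)=x^{a+b-n-1}$ for $a+b>n$, and zero otherwise. Let $\ell_j\in[0,2n)$ be the
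residue of $j(n+1)$ modulo $2n$, and put $I=\{j\ge0:\ell_j<n\}$. This set is periodic modulo
$2n$, and it begins
\begin{equation}
 0,\,2,\,\ldots,\,n-2,\quad n+1,\,n+3,\,\ldots,\,2n-1,\quad 2n .
\label{eqn:I}
\end{equation}
For $j\in I$ we define, using the cup product,
$$
 a_j=x^{\ell_j}\theta^j,\qquad e_j=a_jE .
$$
These are cocycles in $\fg$, of lengths $2j$ and $2j+1$.

\begin{lem}
\label{lem:HH}
The classes $a_j$ and $e_j$, $j\in I$, form a basis of the cohomology of $\fg$. The map $\iota$
identifies this cohomology with the part of $HH^*(A)$ which is invariant under the translation
$P_i\mapsto P_{i+1}$. The rest of $HH^*(A)$ has length zero.
\end{lem}

\begin{proof}
Let $\zeta^{2n}=1$. The $\zeta$-eigenspace of translation on the cochains of $A$ is the complex
of weight zero cochains of $B\ox\Cl_1$, with values in the bimodule twisted on one side by the
automorphism $\zeta^{\rm weight}$. We apply the K\"unneth formula. The factor $\Cl_1$ contributes
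one class, of length zero, which for $\zeta=1$ is the unit. By the periodic resolution of $B$,
the other factor is the cohomology of the $2$-periodic complex
$$
 B\xrightarrow{\ (1-\zeta)x\ }B\xrightarrow{\ (1+\zeta+\cdots+\zeta^n)x^n\ }B
 \xrightarrow{\ (1-\zeta)x\ }\cdots
$$
As $n$ is even, $n+1$ is prime to $2n$. So for $\zeta\ne1$ both coefficients are non-zero, and
the complex is exact in positive length. For $\zeta=1$ we get the usual basis of $HH^*(B)$,
formed by $x^n$ and by $x^\ell\theta^j$ and $x^\ell\theta^jE$, with $0\le\ell<n$ and $j\ge0$.
The last two have weight $\ell-j(n+1)$, and the lemma follows.
\end{proof}

\subsection{A complete family}
By a {\bf structure} we mean an element $\mu=\mu^2+\mu^4+\cdots$ of $\fg$ with $[\mu,\mu]=0$,
where $\mu^2$ is the product of $B$. Then $\iota(\mu)$ is a minimal $A_\infty$-structure on $A$.
If $X$ is an odd cochain all of whose terms have length at least two, the {\bf gauge
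transformation} $\exp(\ad X)$ takes an $A_\infty$-structure to an isomorphic one.

\begin{lem}
\label{lem:family}
There are structures $\mu_u$, depending on parameters $u_j\in\CC$ for $j\in I-\{0\}$, and
polynomial in $u$ in each length, with the following properties.
\begin{itemize}
\item[(i)] For $u=0$ all the higher products vanish.
\item[(ii)] The parameter $u_j$ does not occur in lengths less than $2j$, and in length $2j$ it
occurs only through a term $\pm u_ja_j$.
\item[(iii)] Every minimal $A_\infty$-structure on $A$ is gauge equivalent to some
$\iota(\mu_u)$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\widetilde B=\CC[x]\oplus\CC[x]\xi$, with $\xi$ odd of weight $n+1$. Give it the strictly
unital, $\CC[x]$-multilinear operations determined by
$$
 m^1(\xi)=x^{n+1},\qquad m^j(\xi,\ldots,\xi)=u_jx^{\ell_j}\quad(j\ge2),
$$
where $u_j=0$ for $j\notin I$. (This is a Moore algebra in the sense of~\cite{La}.) In an
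$A_\infty$-relation with all inputs equal to $\xi$, the inner operation gives a multiple of the
unit. So only the two terms with outer operation $m^2$ remain, and they cancel.

The cohomology of $\widetilde B$ is $B$. Let $\mu_u$ be obtained by homotopy transfer, using the
monomials $1,\ldots,x^n$ and the homotopy which takes $x^{n+1+k}$ to $x^k\xi$ and kills the
other monomials. It is strictly unital and has weight zero. In the sum over trees, each interior
edge carries a multiple of $\xi$, and both the homotopy and the projection to $B$ kill such
multiples. So in a tree that contributes, each vertex either multiplies two leaves, or has $j$
interior edges as inputs and gives a factor $u_jx^{\ell_j}$. This proves (i). A tree with a
vertex of the second kind has at least $2j$ leaves. There is one such tree with exactly $2j$
leaves, and its value is
$$
 \pm u_jx^{\ell_j}\,\theta(y_1,y_2)\cdots\theta(y_{2j-1},y_{2j}).
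$$
This proves (ii).

For (iii), suppose that a given $A_\infty$-structure agrees with $\iota(\mu_u)$ in lengths less
than $r$, where $r\ge3$. The difference in length $r$ is an even Hochschild cocycle of $A$. By
lemma~\ref{lem:HH} it is exact, unless $r=2j$ with $j\in I$. In that case we make it exact by
changing $u_j$. A gauge transformation with $X$ of length $r-1$ then removes it. The process
converges, since these lengths tend to infinity.
\end{proof}

\subsection{Rigidity}
Let $\mu$ be a structure. Filtering $(\fg,[\mu,\cdot\,])$ by length gives a spectral sequence
which starts from the classes $a_j$ and $e_j$, with at most one class in each length. Gauge
transformations do not change this spectral sequence. We put
$$
 Z(\mu)=\{j\in I:\ a_j\text{ is not killed by any differential}\}.
$$
Clearly $0\in Z(\mu)$. Let $\mu_*$ be the structure $\mu_u$ with $u_2=1$ and all the other
parameters zero.

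If a cochain has length $r$ and raises the exponent of $x$ by $s$, we call $r+s/n$ its {\bf
degree}. Since $\ell_j\equiv j\pmod n$, we have
\begin{equation}
 \deg a_j=j-\lfloor j/n\rfloor,\qquad\deg e_j=\deg a_j+1 .
\label{eqn:deg}
\end{equation}
The structure $\mu_*$ is homogeneous of degree $2$, because in this case $\widetilde B$ is
graded by $\deg x=\deg\xi=1/n$.

\begin{lem}
\label{lem:ss}
For $\mu=\mu_u$, every non-zero differential takes some $e_i$ to a multiple of some $a_j$.
Moreover
\begin{itemize}
\item[(i)] $\#Z(\mu_u)\le\dim HH^{\ev}(A,\iota(\mu_u))$.
\item[(ii)] If $u_2\ne0$, then $e_0$ kills $a_2$.
\item[(iii)] If $u_2=0$, then $\#Z(\mu_u)\ge3$.
\item[(iv)] $Z(\mu_*)$ is infinite.
\end{itemize}
\end{lem}

\begin{proof}
Differentiating $[\mu_u,\mu_u]=0$ shows that $\partial\mu_u/\partial u_j$ is a cocycle, and its
leading term is $\pm a_j$. The unit $a_0$ is also a cocycle. So all the differentials vanish on
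the $a_j$, and the first assertion follows by parity.

The cocycles just found, for $j\in Z(\mu_u)$, are independent in cohomology: the leading term
of a coboundary is killed in the spectral sequence. By lemma~\ref{lem:HH}, $\iota$ is a filtered
quasi-isomorphism onto the translation invariant summand of the Hochschild complex of
$(A,\iota(\mu_u))$. This gives (i).

The cochain $a_2$ lowers the exponent of $x$ by $2n$. So $[\mu_u,E]$ has leading term
$\pm2n\,u_2a_2$, which is (ii).

Suppose that $u_2=0$. Since $3\notin I$, we have $\mu_u^4=\mu_u^6=0$. So the differentials raise
the length by at least $7$, and $e_i$ can kill $a_j$ only if $j\ge i+4$. By~\eqref{eqn:I} there
are $n+1$ indices $j\le2n$ in $I$, and only $n-2$ indices $i\le2n-4$. This gives (iii).

For $\mu_*$ the differentials raise the degree by one. Let $k\ge1$. By~\eqref{eqn:deg}, both
$a_{2nk-1}$ and $a_{2nk}$ have degree $2k(n-1)$, and $e_{2nk-3}$ is the only class of degree one
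less. So one of the two is never killed, which gives (iv).
\end{proof}

\begin{lem}
\label{lem:gauge}
Let $\mu$ be gauge equivalent to some $\mu_u$ with $u_2\ne0$. Let $\mu'$ be a structure which
agrees with $\mu$ in lengths less than $2j$, where $j\ge3$. Suppose that $j\notin Z(\mu)$, or
that the difference in length $2j$ is exact. Then a gauge transformation of $\mu$ makes them
agree in length $2j$ as well. If this step is carried out for all large $j$, the product of the
gauge transformations converges.
\end{lem}

\begin{proof}
The difference in length $2j$ is a Hochschild cocycle of $B$. If it is exact, we remove it with
a cochain $X$ of length $2j-1$. Otherwise $j\in I$, its class is a multiple of $a_j$, and $a_j$
is killed by some $e_i$. By lemma~\ref{lem:ss} (ii), $i\ne0$. So there is an odd cochain $X$,
starting in length $2i+1\ge3$, such that $[\mu,X]$ starts in length $2j$ with class $a_j$. For
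$c\in\CC$,
$$
 \exp(c\ad X)\,\mu=\mu\pm c\,[\mu,X]+(\text{terms of length greater than }2j).
$$
A suitable $c$ reduces us to the exact case. Each $e_i$ kills at most one $a_j$, so $i$ tends to
infinity with $j$. This gives convergence.
\end{proof}

\begin{prop}
\label{prop:unique}
Suppose that $Z(\mu_u)$ and $Z(\mu_{u'})$ have at most two elements each. Then $\mu_u$ is carried
to $\mu_{u'}$ by gauge transformations, an automorphism $x\mapsto\nu x$ of $B$, and a rescaling.
\end{prop}

\begin{proof}
By lemma~\ref{lem:ss} (iii), $u_2\ne0$. An automorphism $x\mapsto\nu x$ makes $u_2=1$, so that
$\mu=\mu_u$ agrees with $\mu_*$ in lengths less than $6$. By lemma~\ref{lem:ss} (iv), $\mu$ is
not gauge equivalent to $\mu_*$. In view of lemma~\ref{lem:gauge}, this forces $Z(\mu)=\{0,k\}$
for some $k$, and $k>2$ by lemma~\ref{lem:ss} (ii). The same two lemmas allow us to arrange that
\begin{equation}
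 \mu=\mu_*+c\,a_k+(\text{terms of length greater than }2k),\qquad c\ne0 .
\label{eqn:normal}
\end{equation}
Indeed, if $c$ were zero, lemma~\ref{lem:gauge} would apply in every length and would carry $\mu$
to $\mu_*$.

For $2<j\le k$, whether $a_j$ is killed depends only on the terms of length at most $2k$ of
$[\mu,X]$, for cochains $X$ starting in length at least three. By~\eqref{eqn:normal} these terms
are the same for $\mu$ and for $\mu_*$. So $k$ is the least positive element of $Z(\mu_*)$.
Therefore $\mu'=\mu_{u'}$ can be put in the form~\eqref{eqn:normal} with the same $k$ and some
$c'\ne0$.

Now compose $x\mapsto\nu x$ with the rescaling by $\kappa=\nu^n$. This multiplies a cochain of
degree $d$ by $\nu^{n(d-2)}$. It fixes $\mu_*$, and $\deg a_k>2$ by~\eqref{eqn:deg}. So we can
choose $\nu$ to make $c=c'$. Then $\mu$ and $\mu'$ agree in lengths up to $2k$, and
lemma~\ref{lem:gauge} applies to every $j>k$.
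\end{proof}

\begin{thm}
\label{thm:rigid}
Let $n\ge4$ be even. Let $\cC$ and $\cC'$ be Calabi-Yau of odd parity. Suppose that each is
split-generated by a chain of length $n$, and has even Hochschild cohomology of dimension at most
two. Then for some $\kappa\in\CC^*$ the envelopes of $\cC$ and $(\cC')^\kappa$ are
quasi-equivalent, by a functor which matches the two chains up to shifts.
\end{thm}

\begin{proof}
By lemmas~\ref{lem:algebra} and~\ref{lem:family}, the two envelopes are those of
$(A,\iota(\mu_u))$ and $(A,\iota(\mu_{u'}))$, for some $u$ and $u'$. By lemma~\ref{lem:ss} (i),
proposition~\ref{prop:unique} applies. The isomorphism it provides fixes the objects $P_i$ and
multiplies $x$ by a constant. So it preserves the cones of lemma~\ref{lem:algebra}.
\end{proof}

\section{The category $\F(\N_g;\lambda)$}
\label{sec:6}

Fix $g\ge2$ and $\lambda=\pm8(g-2)\sqrt{-1}$, and write $\F=\F(\N_g;\lambda)$. The category
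$\cC=\F\ox\Cl_g$ is Calabi-Yau of parity $4g-3$, which is odd. We shall check that it satisfies
the other hypotheses of theorem~\ref{thm:rigid}, with $n=2g$.

\subsection{The chain}
Write $C_i=C_{\delta_i}$, and let $\N'_i\cong\N_{g-1}$ be the base of this sphere bundle.

\begin{lem}
\label{lem:compose}
For $i\ne j$, the composition of $C_i$ and $C_j^t$ is an embedded correspondence from $\N'_i$ to
$\N'_j$. If $|i-j|=1$ it is the graph of a symplectomorphism. If $|i-j|>1$ it is empty for $g=2$,
and for $g>2$ it is also an embedded composition of two correspondences through $\N_{g-2}$.
\end{lem}

\begin{proof}
If $|i-j|=1$, choose generators so that the holonomies along the two curves are $A_g$ and $B_g$.
Then $C_i\cap C_j=\{A_g=B_g=-1\}$ is a section of both sphere bundles.

If $|i-j|>1$, the curves are disjoint and independent in homology, so we may take the holonomies
to be $A_g$ and $A_{g-1}$. Then $C_i\cap C_j$ is a bundle over $\N_{g-2}$ with fibre coordinates
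$(B_{g-1},B_g)$. It embeds in $\N'_i\x\N'_j$ as the fibre product over $\N_{g-2}$ of
$\{A_{g-1}=-1\}\subset\N'_i$ and $\{A_g=-1\}\subset\N'_j$.

In both cases the linearised equations cut out the tangent space of the intersection, which has
codimension six. So $C_i$ and $C_j$ are transverse.
\end{proof}

Let $T_1\subset\N'_1$ be the brane of lemma~\ref{lem:torus}. Define $T_{i+1}\subset\N'_{i+1}$ as
the image of $T_i$ under the symplectomorphism of lemma~\ref{lem:compose}. Let $L_i\subset C_i$
be the preimage of $T_i$. It is the embedded composition of $T_i$ and $C_i$, so it is an object of
$\F$ isomorphic to $(T_i,C_i)$. By construction, up to shift,
\begin{equation}
 (L_j,C_i^t)\cong T_i\qquad\text{for }|i-j|=1 .
\label{eqn:back}
\end{equation}

\begin{prop}
\label{prop:chain}
There is a chain $S_1,\ldots,S_{2g}$ in $D^\pi\cC$ such that $L_i$ is the direct sum of $2^{2g-3}$
shifted copies of $S_i$.
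\end{prop}

\begin{proof}
Put $d=2^{3g-6}$. As $L_i$ is a sphere bundle over $T_i$, the bound~\eqref{eqn:oh} gives
$\dim HF(L_i,L_i)\le2d$. For $|i-j|=1$, adjunction and~\eqref{eqn:back} give
$\dim HF(L_i,L_j)=\dim HF(T_i,T_i)=d$. For $|i-j|>1$ we claim that $HF(L_i,L_j)=0$. If $g=2$ the
two Lagrangians are disjoint. If $g>2$, lemma~\ref{lem:compose} expresses this group as a space of
morphisms in $\F^\#(\N_{g-2};\lambda)$. It vanishes because $QH^*(\N_{g-2})_\lambda=0$, by
proposition~\ref{prop:local}.

The functor of $C_i$ gives a unital homomorphism from $HF(T_i,T_i)\ox\Cl_g\cong\Cl_{4g-6}$ to the
endomorphisms of $L_i$ in $\cC$. The source is a graded matrix algebra of size $m=2^{2g-3}$. Its
matrix units split $L_i$ into $m$ shifted copies of one object $S_i$. Since $m^2=2^gd$,
\begin{equation}
 \dim HF(L_i,L_j)=d\,\dim\Hom(S_i,S_j).
\label{eqn:count}
\end{equation}
This gives the required dimensions for $i\ne j$. In particular $S_i\ne0$. Also
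$\dim\End(S_i)\le2$, and duality gives equality.
\end{proof}

\subsection{The diagonal}
We now use the local factors of proposition~\ref{prop:local}, first in genus $g-1$ and then in
genus $g$.

\begin{lem}
\label{lem:retract}
The object $(\widetilde C_i)_\lambda$ is non-zero, and up to shift it is a direct summand of
$L_i\x L_i$.
\end{lem}

\begin{proof}
Let $\Delta'$ be the diagonal of $\N'_i$. The space
$\Hom(\Delta'_\lambda,T_i\x T_i)\cong HF(T_i,T_i)$ is non-zero. Since $|\lambda|=8(g-2)$ is the
largest modulus in genus $g-1$, proposition~\ref{prop:local} gives $\End(\Delta'_\lambda)=\CC$.
By~\eqref{eqn:dual} some composite $\Delta'_\lambda\to T_i\x T_i\to\Delta'_\lambda$ is non-zero,
hence invertible. So $\Delta'_\lambda$ is a summand of $T_i\x T_i$, up to shift.

Apply the functor of $C_i\x C_i$. It takes $T_i\x T_i$ to $L_i\x L_i$ and $\Delta'$ to
$\widetilde C_i$, both compositions being embedded. By theorem~\ref{thm:quilts} (ii) it takes
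$\Delta'_\lambda$ to $(\widetilde C_i)_\lambda$.

Finally, for $|i-j|=1$, the cohomology of $\Psi(\widetilde C_i)(L_j,L_j)$ is $HF(T_i,T_i)$,
by~\eqref{eqn:back}. So $(\widetilde C_i)_\lambda\ne0$.
\end{proof}

\begin{prop}
\label{prop:generate}
The object $\Delta_\lambda$ is split-generated by products of objects of $\F$. The branes
$L_1,\ldots,L_{2g}$ split-generate $\F$, and $HH^*(\F)\cong QH^*(\N_g)_\lambda$.
\end{prop}

\begin{proof}
Let $\mathcal P$ be the subcategory split-generated by the products $L\x L_i$, with $L\in\F$ and
$1\le i\le2g$. Let $\phi$ be a symplectomorphism of $\N_g$. Apply $\phi^{-1}\x1$ to the triangle
of theorem~\ref{thm:triangle}, and take the summands at $\lambda$. This gives a morphism
$$
 \Gamma(\phi)_\lambda\to\Gamma(\hat\tau_i\phi)_\lambda
$$
whose cone is non-zero and lies in $\mathcal P$, by lemma~\ref{lem:retract}. Composing these
morphisms along the word~\eqref{eqn:chain}, we get a homogeneous element
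$$
 s\in\End(\Delta_\lambda)=QH^*(\N_g)_\lambda .
$$
By the octahedral axiom, the cones of all the powers of $s$ lie in $\mathcal P$.

The ring is local, so $s$ is invertible or nilpotent. If it were invertible, its first factor
$\Delta_\lambda\to\Gamma(\hat\tau_i)_\lambda$ would be a split monomorphism. The target also has a
local ring of endomorphisms, so this factor would be an isomorphism. But its cone is non-zero.
Hence $s^k=0$ for some $k$. Then $\Delta_\lambda$ is a summand of the cone of $s^k$, so it lies in
$\mathcal P$.

By theorem~\ref{thm:quilts} (iii), $\Psi$ is fully faithful on $\mathcal P$ and takes
$\Delta_\lambda$ to the diagonal bimodule. Thus $\End(\Delta_\lambda)\cong HH^*(\F)$. Also the
diagonal bimodule is split-generated by the bimodules $\Psi(L\x L_i)$. Evaluate these on an object
of $\F$ in the first variable. We find that the Yoneda module of that object is split-generated by
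those of the $L_i$.
\end{proof}

\begin{thm}
\label{thm:main}
Let $g\ge2$ and $\lambda=\pm8(g-2)\sqrt{-1}$. For some $\kappa\in\CC^*$, the envelopes of
$\F(\N_g;\lambda)$ and $\F(\Sigma)^\kappa\ox\Cl_g$ are quasi-equivalent. In particular there is a
$\CC$-linear equivalence of triangulated categories
$$
 D^\pi\F(\N_g;\lambda)\simeq
 \begin{cases}
  D^\pi\F(\Sigma) & \text{if $g$ is even,}\\
  D^\pi\big(\F(\Sigma)\ox\Cl_1\big) & \text{if $g$ is odd.}
 \end{cases}
$$
For odd $g$, the category $D^\pi\F(\N_g;\lambda)$ is not equivalent to $D^\pi\F(\Sigma)$.
\end{thm}

\begin{proof}
By propositions~\ref{prop:chain} and~\ref{prop:generate}, $\cC$ is split-generated by a chain of
length $2g$, and $HH^*(\cC)\cong QH^*(\N_g)_\lambda$. The even part of this ring has dimension two,
by proposition~\ref{prop:local}. By proposition~\ref{prop:surface}, $\F(\Sigma)$ has the same
properties. So theorem~\ref{thm:rigid} identifies the envelopes of $\F\ox\Cl_g$ and
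$\F(\Sigma)^\kappa$, taking $S_i$ to $\delta_i$ up to shift. Tensor once more with $\Cl_g$, and
recall from subsection~\ref{subsec:alg} that $\Cl_k$ does not change the envelope when $k$ is even.
This gives the equivalences.

For odd $g$ the complex dimension of $\N_g$ is even. By~\eqref{eqn:dual}, the Euler form of
$D^\pi\F$ is then symmetric. On the surface we have
$\chi(\delta_1,\delta_2)=-\chi(\delta_2,\delta_1)=\pm1$. This proves the last assertion.
\end{proof}

\begin{rem}
\label{rem:kappa}
On the triangulated categories, the only effect of $\kappa$ is to multiply the identification of
the double shift with the identity by a constant. We do not claim that $\kappa=1$.
\end{rem}

\section{Applications}
\label{sec:7}

We keep the notation of section~\ref{sec:6}. By the equivalence we mean the one between the
envelopes of $\cC=\F\ox\Cl_g$ and $\F(\Sigma)^\kappa$. For $g=2$ the statements of this section go
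back to Smith~\cite{Sm}.

\subsection{Mirror symmetry}
The parity of $g$ disappears from the statement if we use a mirror of the same dimension as $\N_g$.

\begin{cor}
\label{cor:mirror}
The category $D^\pi\F(\N_g;\lambda)$ is equivalent to the split closure of the homotopy category of
$\ZZ/(2g+1)$-equivariant matrix factorisations of the power series
$$
 -xyz+x^{2g+1}+y^{2g+1}+z^{2g+1}+v_1^2+\cdots+v_{3g-6}^2 ,
$$
where the group acts with weights $(1,1,-2,0,\ldots,0)$.
\end{cor}

\begin{proof}
Adding $k$ squares to a potential tensors its category of matrix factorisations with $\Cl_k$, up to
envelopes~\cite{Dy}. As $3g-6\equiv g\pmod2$, the result follows from theorem~\ref{thm:main} and
proposition~\ref{prop:surface}.
\end{proof}

\subsection{Dehn twists and intersection numbers}
Let $\mathsf T_S$ denote the spherical twist along $S$, that is, the cone of the evaluation map
$\Hom(S,-)\ox S\to\mathrm{id}$.

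\begin{prop}
\label{prop:twist}
The symplectomorphism $\hat\tau_i$ acts on the envelope of $\cC$ as $\mathsf T_{S_i}$. Hence the
equivalence carries it to $\mathsf T_{\delta_i}$.
\end{prop}

\begin{proof}
Apply $\Psi$ to the triangle of theorem~\ref{thm:triangle} and tensor with $\Cl_g$. The bimodule
$\Hom(S_i,-)\ox S_i$ has a local ring of endomorphisms. So, by lemma~\ref{lem:retract}, the first
term of the triangle is a sum of shifted copies of it. For $|i-j|=1$, the value of this term on
$(L_j,L_j)$ has cohomology of dimension $2^gd=m^2$. Hence there is exactly one copy.

Its map to the diagonal bimodule is evaluation composed with a homogeneous element
$v\in\End(S_i)$. Suppose that $v$ is a multiple of $\epsilon_i$. As $\epsilon_i^2=0$, the cone
applied to $S_i$ is then the sum of a shift of $S_i$ and the cone of $v$, which is non-zero. This is
impossible, since $\hat\tau_iS_i$ is indecomposable. So $v$ is a non-zero scalar.
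\end{proof}

\begin{cor}
\label{cor:intersection}
Let $\phi$ be a word in $\tau_1^{\pm1},\ldots,\tau_{2g}^{\pm1}$, and let $\hat\phi$ be the
corresponding symplectomorphism of $\N_g$. If $\delta_i$ and $\phi(\delta_j)$ are not isotopic in
$\Sigma$, then
$$
 \dim HF(L_i,\hat\phi L_j)=2^{3g-6}\;\mathrm i\big(\delta_i,\phi(\delta_j)\big),
$$
where $\mathrm i$ is the geometric intersection number.
\end{cor}

\begin{proof}
As in~\eqref{eqn:count}, the left hand side is $d\,\dim\Hom(S_i,\hat\phi S_j)$. Now use
proposition~\ref{prop:twist}. On the surface, spherical twists act on curves as Dehn twists, and the
Floer cohomology of two non-isotopic curves has dimension equal to their geometric intersection
number (see~\cite[section 6]{Se2}).
\end{proof}

\subsection{Instanton homology of mapping tori}
Let $\phi$ be a word as above, and let $\mathsf T_\phi$ be the same word in the twists
$\mathsf T_{\delta_i}$. Write $HH^*(\F(\Sigma),\mathsf T_\phi)$ for the space of morphisms of
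bimodules from the identity to $\mathsf T_\phi$. Let $Y_\phi$ be the mapping torus, with the
$SO(3)$-bundle whose $w_2$ is dual to the section through $p$. By the theorem of Dostoglou and
Salamon~\cite{DoS}, with a suitable orientation of $Y_\phi$, its instanton homology $HF^*(Y_\phi)$ is
$\Hom(\Delta,\Gamma(\hat\phi))$. Thus it splits according to the eigenvalues of $c_1$.

\begin{cor}
\label{cor:instanton}
For every $g\ge2$, the generalised $\lambda$-eigenspace of $HF^*(Y_\phi)$ is isomorphic to
$HH^*(\F(\Sigma),\mathsf T_\phi)$.
\end{cor}

\begin{proof}
The eigenspace is $\Hom(\Delta_\lambda,\Gamma(\hat\phi)_\lambda)$. By
proposition~\ref{prop:generate} both objects are split-generated by products, so this space can be
computed after applying $\Psi$. Morphisms of bimodules are not changed by tensoring with $\Cl_g$ or
by rescaling. The result follows from proposition~\ref{prop:twist}.
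\end{proof}

\begin{rem}
For $g\ge3$ the twists $\tau_i$ generate only hyperelliptic mapping classes. We have not proved that
the equivalence respects the action of the remaining ones.
\end{rem}

\end{document}
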